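\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\vd}{\mathbf d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\weakc}{\stackrel{\mathrm d}{\longrightarrow}}
\newcommand{\probc}{\stackrel{\mathrm P}{\longrightarrow}}
\DeclareMathOperator{\core}{Core}
\DeclareMathOperator{\var}{Var}

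\begin{document}

\title[MST of random graphs with given degrees]{Geometry of the minimal spanning tree of a random graph with given degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60C05, 05C80}
\keywords{Minimal spanning tree, configuration model, random regular graphs, Gromov--Hausdorff--Prokhorov convergence, universality}

\begin{abstract}
Addario-Berry and Sen proved that the minimal spanning tree (MST) of a random $3$-regular graph has the same scaling limit $\cM$ as the MST of the complete graph. They conjectured that this extends to degree sequences with a finite third moment for which the graph is connected with high probability.

We prove the conjecture, and show that it holds for the giant component of every supercritical sequence with convergent third moment. More generally, for sequences above the critical window that satisfy a regularity condition, the MST rescaled by an explicit factor converges to $\cM$ if and only if no single vertex carries a positive fraction of the third factorial moment. This includes barely supercritical sequences and some with an infinite third moment. We also obtain the limit $\cM$ for the uniform $d$-regular graph in the whole range $3\le d\le n-1$. The proof follows the $2$-core of the graph as its heaviest edges are deleted.
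\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite connected multigraph with pairwise distinct edge weights. Exactly one spanning tree of $G$ has least total weight, and it is called the minimal spanning tree (MST). It depends only on the order of the weights. Hence i.i.d.\ continuous weights produce a random tree whose law is determined by $G$. This paper concerns the shape of that tree when $G$ is a large random graph.

Physicists predicted that distances in the MST are of order $n^{1/3}$ whenever the degrees have a finite third moment \cite{BBCHS}. For the complete graph this order was confirmed by Addario-Berry, Broutin and Reed \cite{ABR}. The scaling limit was then found in two cases. Both statements below refer to the Gromov--Hausdorff--Prokhorov (GHP) topology, with the graph distance and the uniform probability measure on the vertices.

\begin{thm}\label{thm:known}
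\begin{enumerate}[\upshape(a)]
\item {\upshape(Addario-Berry, Broutin, Goldschmidt and Miermont \cite{ABGM})} The MST of the complete graph on $n$ vertices, with distances divided by $n^{1/3}$, converges in distribution to a random compact measured real tree $\cM$. Almost surely $\cM$ is binary.
\item {\upshape(Addario-Berry and Sen \cite[Theorems 2.1 and 2.2]{AS})} The MST of the $3$-regular configuration model on $n$ vertices, with distances divided by $(6n)^{1/3}$, converges in distribution to $\cM$. So does that of the uniform simple $3$-regular graph.
\end{enumerate}
\end{thm}

The proof of (b) rests on the fact that the kernel of a near-critical Erd\H os--R\'enyi graph is $3$-regular, and it does not apply to other degrees. Addario-Berry and Sen conjectured that the limit is the same for degree sequences with convergent third moment, under conditions that make the graph connected with high probability \cite[Conjecture 7.2]{AS}.

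Since then, Safsafi \cite{Saf} has found the order of the diameter for a rank-one inhomogeneous model under moment conditions. Bhamidi and Sen \cite{BS} have constructed different limits for inhomogeneous graphs with power-law exponent in $(3,4)$, and Broutin and Marckert \cite{BM} have built $\cM$ from a Brownian path. To our knowledge the conjecture has remained open, even for $4$-regular graphs.

We prove the conjecture and remove its connectivity hypothesis. We then replace the moment hypothesis by a Lindeberg-type condition, which is also necessary within the class we consider. Finally we treat uniform $d$-regular graphs for every $d=d(n)\ge3$, so that the two parts of Theorem~\ref{thm:known} become the endpoints of one statement. Theorem~\ref{thm:known}(b) is used to identify the limit. No result on critical random graphs is needed beyond that.

\subsection{Organization of the paper}
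The models are defined in Section~\ref{sec:models} and the results are stated in Section~\ref{sec:res}. Section~\ref{sec:def} collects notation and facts about kernels. Section~\ref{sec:mst} describes an exploration that builds the graph and its MST together. Section~\ref{sec:idea} explains the argument and the origin of its ingredients, and Section~\ref{sec:proofs} contains the proofs. Section~\ref{sec:disc} lists what remains open.

\subsection{Random graph models}\label{sec:models}
For each $n$ let $\vd=(d_v,\ v\in[n])$ be nonnegative integers with even sum. Attach $d_v$ half-edges to $v$ and match all half-edges uniformly at random. The resulting multigraph is the \emph{configuration model} $\cG_{n,\vd}$. Conditioned to be simple, it is the uniform simple graph with these degrees, which we denote by $\overline\cG_{n,\vd}$. We write $\overline\cG_{n,d}$ when every degree equals $d$.

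\section{Main results}\label{sec:res}

\noindent\textbf{Convention.} The MST of a graph means the MST of its largest component under i.i.d.\ continuous weights. It carries the graph distance and the uniform probability measure on its vertices. For a metric measure space $X$, the space $\alpha X$ has all distances multiplied by $\alpha$. We write $M^{\vd}$ and $\overline M^{\vd}$ for the MSTs of $\cG_{n,\vd}$ and $\overline\cG_{n,\vd}$.

\medskip

With $(x)_j=x(x-1)\cdots(x-j+1)$, put
\[
m_j=\sum_v(d_v)_j,\qquad R=m_2-m_1,\qquad \Delta=\max_vd_v,\qquad \varrho=m_3^{-1/3},\qquad a_n=\frac{m_2}{m_3^{2/3}}.
\]
For $s\in(0,1]$ let $X_v(s)$ be $\mathrm{Binomial}(d_v,s)$, and define
\[
h(s)=\sum_v\E[X_v(s);\,X_v(s)\ge2],\qquad f(s)=\sum_v\E[X_v(s);\,X_v(s)\ge3],\qquad L(s)=\frac{h(s)}{f(s)}.
\]
The ratio $L(s)$ will be the typical distance between branch points in the $2$-core at stage $s$ of our exploration.

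\begin{ass}\label{ass}
We have $m_3>0$, and
\begin{enumerate}[\upshape(i)]
\item $R/m_3^{2/3}\to\infty$ as $n\to\infty$;
\item $\displaystyle\lim_{\lambda\to\infty}\limsup_{n\to\infty}\frac1{a_n}\int_{\lambda\varrho}^1L(s)\log(s/\varrho)\,\frac{ds}s=0$.
\end{enumerate}
\end{ass}

Here $R=\sum_vd_v(d_v-2)$ is the Molloy--Reed parameter \cite{MR}, and (i) places $\vd$ above the critical window (compare \cite{DHLS}). Since $R\le\min(m_2,m_3)$, (i) implies $\varrho\to0$ and $a_n\to\infty$.

\begin{thm}[Scaling limit for given degrees]\label{thm:main}
Under Assumption~\ref{ass},
\[
a_n^{-1}M^{\vd}\weakc\cM\quad\text{in the GHP topology}
\]
if and only if $\Delta^3=o(m_3)$. If in addition $m_2=O(m_1)$, the same holds for $\overline M^{\vd}$.
\end{thm}

\begin{cor}\label{cor}
\begin{enumerate}[\upshape(a)]
\item Assumption~\ref{ass}(ii) holds whenever $m_3=O(\#\{v:d_v\ge3\})$.
\item Suppose the empirical degree distribution converges to a law $\nu$, weakly and with convergence of the third moment to a finite limit $\sum_ii^3\nu(i)$. Suppose also that $\sum_ii(i-2)\nu(i)>0$. Then $n^{-1/3}M^{\vd}$ and $n^{-1/3}\overline M^{\vd}$ converge in distribution to $\beta(\nu)\cM$ in the GHP topology, where
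\[
\beta(\nu)=\Big(\sum_i(i)_2\nu(i)\Big)\Big(\sum_i(i)_3\nu(i)\Big)^{-2/3}.
\]
\item Suppose $d_v\asymp(n/v)^{1/3}$ uniformly in $v\in[n]$, and $\liminf R/n>0$. Then $a_n\asymp n^{1/3}(\log n)^{-2/3}$, and $a_n^{-1}M^{\vd}$ and $a_n^{-1}\overline M^{\vd}$ converge in distribution to $\cM$ in the GHP topology.
\end{enumerate}
\end{cor}

Part (b) contains \cite[Conjecture 7.2]{AS}, whose hypotheses force $\nu$ to be supported on $\{3,4,\dots\}$. Part (c) is a power law with exponent $4$, for which the third moment diverges. The next theorem allows degrees so large that the configuration model is almost never simple.

\begin{thm}[Scaling limit for all regular degrees]\label{thm:reg}
Let $d=d(n)$ satisfy $3\le d\le n-1$ with $nd$ even, and let $\overline M_{n,d}$ be the MST of $\overline\cG_{n,d}$. Then
\[
\Big(\frac{(d-2)^2}{n\,d(d-1)}\Big)^{1/3}\,\overline M_{n,d}\weakc\cM\quad\text{in the GHP topology.}
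\]
\end{thm}

\begin{rem}\label{rem:example}
Assumption~\ref{ass}(ii) cannot be dropped. For even $k\to\infty$, take $k$ vertices of degree $k$ and $k^3$ vertices of degree $2$. Then (i) holds, $\Delta^3=o(m_3)$, and $a_n\sim3k^{1/3}$. By Lemma~\ref{lem:kernel} below, the largest component is with high probability a subdivision of a multigraph with $k^2/2$ edges, and it contains almost all vertices. One of those edges is subdivided into at least $k$ pieces, of which the MST omits at most one. So the MST has diameter at least $(k-1)/2\gg a_n$.
\end{rem}

\section{Definitions and preliminary results}\label{sec:def}

\subsection{Notation and conventions}
We abbreviate ``with probability tending to one'' to whp, and use $O_P$ and $o_P$ in the usual way. The letters $c$ and $C$ denote positive constants that may change from line to line. The number of vertices of a graph $A$ is $|A|$.

The GHP distance between two compact metric probability spaces is the infimum, over isometric embeddings in a common space, of the larger of the Hausdorff and Prokhorov distances. Ignoring the measures gives the Gromov--Hausdorff (GH) distance. A GH-tight sequence has tight covering numbers at each radius. If every point of a tree is within distance $\eps$ of a subtree, then the tree is within GHP distance $\eps$ of the subtree equipped with the projected measure.

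\subsection{Cores and kernels}
The graph $\core(G)$ is the maximal subgraph of $G$ with minimum degree at least $2$. A component is \emph{complex} if it has more edges than vertices. In a graph of minimum degree at least $2$, the other components are cycles. The complex components are unions of \emph{threads}, that is, paths (possibly closed) whose ends have degree at least $3$ and whose interior vertices have degree $2$. Replacing each thread by a single edge gives the \emph{kernel}.

Part (b) of the next lemma is a quantitative form of a classical connectivity estimate; see \cite{Luc}.

\begin{lem}\label{lem:kernel}
Consider a configuration model with all degrees at least $2$, in which the vertices of degree at least $3$ have $N>0$ half-edges in total.
\begin{enumerate}[\upshape(a)]
\item The kernel is a configuration model. Given the kernel and the set of the $b$ degree-$2$ vertices on threads, the numbers of these vertices on the threads form a uniform weak composition of $b$, and their labels are in uniform order. A given vertex of degree $2$ lies in a cycle component with probability $1/(N+1)$.
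\item The kernel is disconnected with probability at most $C/N$. A uniform edge, conditioned to lie on a thread, is a bridge with probability at most $C/N$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppressing a vertex of degree $2$ turns a uniform matching into a uniform matching. This gives the first claim. It also gives the last, on suppressing all the other vertices of degree $2$. The second claim holds because each ordered arrangement of the $b$ vertices on the threads comes from $2^b$ matchings.

(b) Let $\phi(x)=-x\log x-(1-x)\log(1-x)$, and let $m\le N/2$ be even. A given set of $m$ kernel half-edges is matched within itself with probability
\[
\binom{N/2}{m/2}\Big/\binom Nm\le\binom{N/2}{m/2}^{-1}\le C\sqrt m\,e^{-N\phi(m/N)/2}.
\]
A vertex set with $m$ half-edges has at most $m/3$ of the at most $N/3$ kernel vertices. So there are at most $e^{N\phi(m/N)/3}$ such sets. The values $m\ge6$ therefore contribute at most $C\sum_{6\le m\le N/2}\sqrt m\,(m/N)^{m/6}=O(1/N)$ to the probability of disconnection. The value $m=2$ is impossible, and $m=4$ contributes $N\cdot O(N^{-2})$.

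By (a), the thread containing the uniform edge is a uniform kernel edge $uv$. If it is a bridge then $u\ne v$, and the other $N-2$ half-edges are uniformly matched. Moreover some set of $m\le(N-2)/2$ of them is matched within itself and belongs to one of $u,v$ together with at most $(m-2)/3$ other vertices. For $m\in\{2,4\}$ there are at most two such sets, each with probability $O(1/N)$. For $m\ge6$ the previous sum applies, up to a factor $2$.
\end{proof}

\section{Properties of minimal spanning trees}\label{sec:mst}

\subsection{Deleting edges from the core}
Let $G$ have distinct weights, and let $F$ be the union of the MSTs of its components. An edge is missing from $F$ exactly when it is the heaviest edge of some cycle. Put $\cK_0=\core(G)$. While $\cK_i$ is nonempty, let $e_i$ be its heaviest edge and put $\cK_{i+1}=\core(\cK_i\setminus e_i)$.

\begin{lem}\label{lem:delete}
The edges missing from $F$ are precisely those $e_i$ that are not bridges of $\cK_i$. Consequently, $F$ restricted to a component of $\cK_i$ is the MST of that component.
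\end{lem}

\begin{proof}
If $e_i$ lies on a cycle of $\cK_i$, it is the heaviest edge of that cycle. Conversely, given a cycle, let $\cK_i$ be the last core containing it. Then $e_i$ lies on the cycle and is its heaviest edge. For the second claim, apply the first to $\cK_i$.
\end{proof}

With i.i.d.\ weights, $e_i$ is uniform among the edges of $\cK_i$, given $G$ and $e_0,\dots,e_{i-1}$.

\subsection{An exploration of the configuration model}\label{sec:explore}
Give each half-edge an independent uniform mark in $(0,1)$, and let time $s$ run from $1$ \emph{down} to $0$. Initially all half-edges are \emph{free}. A free half-edge \emph{rings} when $s$ reaches its mark, and it is then no longer free. The ring has \emph{type} $1$, $2$ or $3$ according as its vertex had one, two, or at least three free half-edges just before. A \emph{leaf} is a vertex with exactly one free half-edge. Repeat the following until no free half-edge remains.
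\begin{itemize}
\item \emph{Peel.} If there is a leaf, choose one: the vertex of the last ring if that is a leaf, and otherwise the leaf with smallest label. Withdraw its half-edge, which ceases to be free, and pair it with the next half-edge to ring. Direct the new edge away from the leaf.
\item \emph{Cut.} If there is no leaf, pair the next two half-edges to ring.
\end{itemize}

Let $\cF_s$ be the history up to time $s$. At any stopping time $s$, the marks of the free half-edges are conditionally i.i.d.\ uniform on $(0,s)$. So every partner is chosen uniformly, and every cut is a uniform edge of the current core. The exploration therefore generates $G=\cG_{n,\vd}$ together with the sequence $(e_i)$. By Lemma~\ref{lem:delete}, $F$ consists of the peeled edges and of those cuts that are bridges of the current core.

\emph{Round $0$} consists of the peelings before the first cut. It ends at a time $\sigma$, with $\sigma=1$ if there are no leaves initially. Each later round consists of a cut and the peelings that follow it. The times at which rounds end are called \emph{core times}. At a core time $\tau$ the unpaired half-edges will form the current core $\cK(\tau)$. If $\tau$ is a stopping time then, given $\cF_\tau$, this core is a configuration model, and the later cuts may be generated by giving it i.i.d.\ weights.

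From now on $X_v(s)$ is the number of half-edges at $v$ with mark below $s$. Set
\[
H(s)=\sum_vX_v(s)\ind_{\{X_v(s)\ge2\}},\qquad N(s)=\sum_vX_v(s)\ind_{\{X_v(s)\ge3\}},\qquad D(s)=\max_vX_v(s).
\]
We record three observations.
\begin{enumerate}[(E1)]
\item Half-edges are withdrawn only from leaves. So if $X_v(s)\ge2$ then $v$ has exactly $X_v(s)$ free half-edges, and otherwise it has at most one. Thus $N$ half-edges would ring with type $3$, and $H-N$ with type $2$. Given its time, the next ring is uniform among the free half-edges.
\item In a round other than round $0$, each half-edge of the cut starts a chain of rings, which continues through rings of type $2$ and stops at the first ring of type $1$ or $3$. Hence the round has at most two rings of type $3$, and it lowers $N$ by at most $6$. At most one leaf is present while a ring is awaited, and a ring of type $1$ ends the round.
\item Each vertex has at most one outgoing peeled edge, and the edges of a directed path are created in order. If a peeled edge is completed by a ring of type $2$, its head is peeled at the next step.
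\end{enumerate}
A \emph{token} placed on a vertex moves along the outgoing edge whenever the vertex it occupies is peeled.

\subsection{Subdivided cubic graphs}
Let $k$ be even. Take the configuration model with $k$ vertices of degree $3$ and $b$ of degree $2$, conditioned to be connected. Let $T_{k,b}$ be its MST, with distances multiplied by $(6k)^{2/3}/(2b)$ and with the uniform measure on the $b$ vertices of degree $2$.

\begin{lem}\label{lem:Tk}
For each even $k\ge2$, as $b\to\infty$, $T_{k,b}$ converges in distribution in the GHP topology to a limit $T_k$.
\end{lem}

\begin{proof}
Give each kernel edge the largest weight on its thread. The MST is obtained by deleting the heaviest edge from each thread that is outside the MST of the kernel. By Lemma~\ref{lem:kernel}(a), the thread lengths divided by $b$ converge to a uniform point $(\xi_e)$ of the simplex, independent of the kernel. Take the weights uniform on $[0,1]$. Then the variables $b(1-\text{largest weight on }e)$ converge jointly to conditionally independent exponentials with rates $\xi_e$, and the relative positions of the heaviest edges converge to independent uniforms. The limiting exponentials are almost surely distinct. So $T_{k,b}$ converges to the limiting metric graph, cut open at the corresponding points and equipped with normalized length measure.
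\end{proof}

\section{Idea of proof}\label{sec:idea}

By (E1), the degrees of the core at a core time $s$ are read off from independent binomial variables. When $\Delta s$ is small, the core has about $m_2s^2/2$ vertices of degree $2$ and about $m_3s^3/6$ of degree $3$. Stop when $k$ vertices of degree $3$ remain, where $k\to\infty$ slowly. There are then about $(6k)^{2/3}a_n/2$ vertices of degree $2$, so the MST of the core, divided by $a_n$, is close to $T_k$. The law of $T_k$ does not depend on $\vd$.

Two things remain to be shown: the rest of the MST stays close to this core, and its mass is spread evenly over the core. Both follow by tracking tokens. While $s$ falls by a constant factor, a token makes about $L(s)$ moves. Two tokens meet during that period with probability $O(\E D(s)/f(s))$. Applying all this to the $3$-regular sequence and using Theorem~\ref{thm:known}(b) shows that $T_k\to\cM$, which then gives the general case.

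Several ingredients come from earlier work. Independent clocks on half-edges were used by Janson and Luczak \cite{JL} to study the $k$-core. Summing distances over scales goes back to \cite{ABR}. Cycle-breaking in a kernel, and exchangeability as a way to control the measure, are from \cite{ABGM} and \cite{AS}. The condition $\Delta^3=o(m_3)$ is the analogue of a condition of Aldous \cite{Ald} for the multiplicative coalescent.

For Theorem~\ref{thm:reg} we show that the lightest $O(n)$ edges are close in total variation to a uniform graph with given degrees. This uses switchings in the manner of McKay \cite{McK} and a sequential process of the kind studied by Steger and Wormald \cite{SW}. The heavier edges are handled by counting trees in an expander, as in \cite{FKM}.

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:reg} and Corollary~\ref{cor}}\label{sec:proofs}

In Sections~\ref{sec:degrees}--\ref{sec:simple}, Assumption~\ref{ass} is in force, $n$ is large, and $G=\cG_{n,\vd}$.

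\subsection{Degrees along the exploration}\label{sec:degrees}
We have $\E H=h$ and $\E N=f$, and
\begin{equation}\label{eq:hf}
h(s)=s\sum_v(d_v)_2\int_0^s(1-u)^{d_v-2}\,du,\qquad f(s)=s\sum_v(d_v)_3\int_0^su(1-u)^{d_v-3}\,du.
\end{equation}
So $h(s)/s$ and $f(s)/s$ are nondecreasing, and $h(s)/s^2$ and $f(s)/s^3$ are nonincreasing. Also
\begin{equation}\label{eq:small}
(1-s)^{\Delta-2}\le\frac{h(s)}{m_2s^2}\le1,\qquad(1-s)^{\Delta-2}\le\frac{2f(s)}{m_3s^3}\le1.
\end{equation}
Since $\Delta-2\le1/\varrho$, this gives $f(\varrho)\ge1/8$ and $h(\varrho)\ge a_n/4$.

Removing one half-edge changes $N$ by at most $3$, and only if that half-edge is counted in $N$. The same is true of $H$. The Efron--Stein inequality then gives the first two bounds in
\begin{equation}\label{eq:var}
\var N(s)\le9f(s),\qquad\var H(s)\le9h(s),\qquad\E D(s)\le2+s/\varrho.
\end{equation}
The third follows from $(D-2)_+^3\le\sum_v(X_v)_3$, because the sum has mean $m_3s^3$.

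Let $j_n=\lceil\log(1/\varrho)\rceil$ and $s_j=e^{j-j_n}$ for $j\le j_n$, so that $e^{j-1}\varrho<s_j\le e^j\varrho$. Put $I_j=(s_{j-1},s_j]$, and let $f_j,h_j,L_j$ be the values of $f,h,L$ at $s_j$. On $I_j$ each of these three functions varies by a bounded factor. For $j\ge1$ the bounds above give
\begin{equation}\label{eq:fj}
ce^j\le f_j\le e^{3j},\qquad h_j\ge ce^ja_n,\qquad\frac{1+\E D(s_j)}{f_j}\le\frac{CL_j}{a_n}.
\end{equation}
Assumption~\ref{ass}(ii) implies that
\begin{equation}\label{eq:sum}
\sum_{j=J}^{j_n}jL_j=o(a_n)\quad\text{whenever }J=J_n\to\infty.
\end{equation}

Let $\cR_J$ be the event that $|N(s_j)-f_j|\le f_j/4$ and $|H(s_j)-h_j|\le h_j/4$ for all $J-1\le j\le j_n$. By \eqref{eq:var} and \eqref{eq:fj},
\begin{equation}\label{eq:R}
\pr(\cR_J^c)\le Ce^{-J}.
\end{equation}
Call the state at a time in $I_j$ \emph{regular} if $\frac34f_{j-1}\le N\le\frac54f_j$ and $\frac34h_{j-1}\le H\le\frac54h_j$. In a regular state $N\asymp f_j$ and $H/N\asymp L_j$. Since $N$ and $H$ are monotone, on $\cR_J$ all states in $I_j$ with $j\ge J$ are regular. In the estimates below we count only steps taken from regular states. This restriction is adapted to the filtration, and on $\cR_J$ it discards nothing.

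Let $\tau_j$ be the first core time in $(0,s_j]$, so that $\tau_j=\sigma$ when $\sigma\le s_j$. Let $\cC_j$ be the union of the complex components of $\cK(\tau_j)$. Because $f_j\ge ef_{j-1}$, on $\cR_J$ with $J$ large the variable $N$ drops by more than $6$ during $I_j$ for each $j\ge J$. By (E2),
\begin{equation}\label{eq:tau}
\text{on }\cR_J,\quad\text{if $j\ge J$ and $\sigma>s_j$ then }\tau_j\in I_j.
\end{equation}

\begin{lem}\label{lem:sigma}
For $1/e\le\lambda<1/\varrho$,
\[
\pr(\sigma\le\lambda\varrho)\le\frac{16}{\lambda(R\varrho^2)^2}+\frac{2\lambda}{R\varrho^2}.
\]
\end{lem}

\begin{proof}
We may assume that there is a leaf initially. During round $0$, while a ring is awaited, let $x_v$ be the number of free half-edges at $v$, and put $Z=\sum_vx_v(x_v-2)$. Initially $Z=R+1$. A ring at $v$, together with the withdrawal that follows it, changes $Z$ by $-2(x_v-2)$. We use the same increment at the last ring of the round.

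Rings at $v$ occur at rate $x_v/s$ per unit decrease of $s$. So $Z$ has drift $-2Z/s$, and $Y=Z/s^2$, stopped at $\sigma$, is a martingale. Stop it also when it first falls below $R/2$. Before then $Z\ge0$, so its predictable quadratic variation grows at rate
\[
4s^{-5}\sum_vx_v(x_v-2)^2=4s^{-5}\Big(\sum_v(x_v)_3-Z\Big)\le4s^{-5}\sum_v(X_v(s))_3.
\]
The right side has mean $4m_3s^{-2}$, so the stopped martingale has variance at most $4m_3/s$ at time $s$. Hence $Y$ falls below $R/2$ by time $s$ with probability at most $16m_3/(sR^2)$.

If this has not happened and round $0$ is still running at time $s$, then $\sum_v(X_v(s))_3\ge Z\ge Rs^2/2$. By Markov's inequality this has probability at most $2m_3s/R$. Take $s=\lambda\varrho$.
\end{proof}

\subsection{GHP convergence of the MST of $\cG_{n,\vd}$}\label{sec:conv}
We state two propositions and deduce the convergence from them. They are proved in Sections~\ref{sec:height} and~\ref{sec:mass}, and they require no hypothesis on $\Delta$. In both, $J=J_n\to\infty$ satisfies $e^{2J}=o(R\varrho^2)$. Then $2J\le j_n$, and by \eqref{eq:R} and Lemma~\ref{lem:sigma} the event $\cR_J\cap\{\sigma>s_{2J}\}$ holds whp.

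\begin{prop}\label{prop:height}
Whp $G$ has exactly one complex component $\cC$, and $\cC_J$ is a nonempty connected subgraph of $\cC$. Every vertex of $\cC$ is within distance $o_P(a_n)$ of $\cC_J$ in $F$, uniformly in the vertex.
\end{prop}

Let $W$ be the set of vertices whose component in $G$ contains a cycle. It is $\cF_\sigma$-measurable.

\begin{prop}\label{prop:mass}
Start two tokens at independent uniform vertices of $W$. Whp they occupy distinct vertices of $\cC_J$ at time $\tau_J$. Moreover $|\cC|/|W|\probc1$, and whp $\cC$ is the largest component of $G$.
\end{prop}

\begin{proof}[Proof of convergence in Theorem~\ref{thm:main} for $M^{\vd}$]
Assume $\Delta\varrho\to0$. Let $k=k_n\to\infty$ be even, and put $J=\lfloor\frac13\log k\rfloor$. We take $k$ to grow so slowly that
\begin{equation}\label{eq:slow}
e^{8J}\Delta\varrho\to0,\qquad e^{2J}=o(R\varrho^2),\qquad k^2=o(a_n),
\end{equation}
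and that the Prokhorov distance between the laws of $T_{k,b}$ and $T_k$ tends to $0$ uniformly in $b\ge a_n$. By Lemma~\ref{lem:Tk} there is a sequence $\bar k_n\to\infty$ such that any $k_n\to\infty$ with $k_n\le\bar k_n$ will do.

\smallskip
\emph{Step 1: the stopped core.} We have $\E\sum_v(X_v(s_{2J}))_4\le\Delta m_3s_{2J}^4\to0$, so whp $D(s_{2J})\le3$. From then on $N$ is a multiple of $6$ at core times, because a core has an even number of vertices of odd degree. Let $\tau_*$ be the first core time with $N\le3k$. By \eqref{eq:small} and \eqref{eq:tau}, whp $N(\tau_{2J})\ge ce^{6J}>3k$. So (E2) shows that whp $N(\tau_*)=3k$.

Put $s_*=(6k)^{1/3}\varrho$. By \eqref{eq:small} and \eqref{eq:var}, for each fixed $u>0$,
\[
N(us_*)/(3k)\probc u^3,\qquad H(us_*)/\big((6k)^{2/3}a_n\big)\probc u^2.
\]
Monotonicity gives $\tau_*/s_*\probc1$ and $H(\tau_*)=(1+o_P(1))(6k)^{2/3}a_n$. In particular $s_J<\tau_*<s_{J+3}$ whp.

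Let $\cC_*$ be the union of the complex components of $\cK(\tau_*)$, and let $b$ be its number of vertices of degree $2$. By Lemma~\ref{lem:kernel}, $\cC_*$ is connected whp, and
\[
\theta_n:=(6k)^{2/3}a_n/(2b)\probc1.
\]
Let $\cH$ be the $\sigma$-field generated by $\cF_{\tau_*}$, the vertex set of $\cC_*$, the event that $\cC_*$ is connected, and the edges and weights of the cycle components of $\cK(\tau_*)$. Work on the $\cH$-measurable event, of probability $1-o(1)$, that $\cC_*$ is connected, has $k$ vertices of degree $3$ and none of higher degree, and has $b\ge a_n$.

Let $\widehat M_n$ be the restriction of $F$ to $\cC_*$, with distances multiplied by $\theta_n/a_n$ and with the uniform measure on the vertices of degree $2$ in $\cC_*$. By Lemma~\ref{lem:delete},
\begin{equation}\label{eq:law}
\text{given $\cH$, the space $\widehat M_n$ has the law of $T_{k,b}$.}
\end{equation}

\smallskip
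\emph{Step 2: the metric.} Whp $\cC_J\subset\cC_*\subset\cC$, so the two propositions give
\[
d_{\mathrm{GH}}\big(\theta_na_n^{-1}M^{\vd},\widehat M_n\big)\probc0.
\]
The $3$-regular sequence has $a_n=(6n)^{1/3}$. It satisfies all our hypotheses, by Corollary~\ref{cor}(a), whose proof is a direct computation. Apply the last display to this sequence, with a sequence $k_n$ that takes every large even value. Theorem~\ref{thm:known}(b) and \eqref{eq:law} then show that $T_k\weakc\cM$ in the GH topology as $k\to\infty$. Returning to general $\vd$, we conclude that $(\widehat M_n)$ is GH-tight.

\smallskip
\emph{Step 3: the measure.} Let $\mu$ be the projection in $F$ of the uniform measure on $\cC$ onto $\cC_*$. Whether an earlier cut was a bridge depends on the connected graph $\cC_*$ only through its vertex set. Hence $\mu$ is $\cH$-measurable.

A token that is in $\cC_J$ at time $\tau_J$ was, at time $\tau_*$, at the projection of its starting point onto $\cC_*$. Tokens that meet never separate. So Proposition~\ref{prop:mass} gives
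\begin{equation}\label{eq:atoms}
\sum_v\mu(v)^2\probc0.
\end{equation}

Suppose $D(s_{2J})\le3$, $\sigma>s_{2J}$ and $\tau_*<s_{J+3}$. A vertex of degree $3$ in $\cC_*$ has had no ring since time $s_{2J}$. So a token found there at time $\tau_*$ was already there at time $s_{2J}$, and all three half-edges have marks below $s_{J+3}$. Given the history at time $s_{2J}$, this has probability at most $e^{-3(J-3)}$. Thus $\mu$ gives total mass $o_P(1)$ to the vertices of degree $3$.

Fix $\delta>0$. Partition the $b$ positions of degree $2$ into sets $A_1,\dots,A_p$ of diameter at most $\delta$ in $\widehat M_n$, without looking at the labels that occupy them. By Step 2 we can do this with $p=O_P(1)$. By Lemma~\ref{lem:kernel}(a), given $\cH$ and the unlabelled weighted graph, $\mu(A_i)$ is the sum of a sample of size $|A_i|$ drawn without replacement from the $b$ masses. Its conditional mean is $(1-o_P(1))|A_i|/b$, and its conditional variance is at most $\sum_v\mu(v)^2$. By \eqref{eq:atoms}, $\sum_i\big|\mu(A_i)-|A_i|/b\big|\probc0$. Since $\delta$ is arbitrary, this and Proposition~\ref{prop:height} give
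\begin{equation}\label{eq:close}
d_{\mathrm{GHP}}\big(\theta_na_n^{-1}M^{\vd},\widehat M_n\big)\probc0.
\end{equation}

As in Step 2, the $3$-regular case of \eqref{eq:close} shows that $T_k\weakc\cM$ in the GHP topology. The general case of \eqref{eq:close}, together with \eqref{eq:law}, completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:height}}\label{sec:height}
Throughout we work on $\cR_J\cap\{\sigma>s_{2J}\}$.

\smallskip
\emph{Directed paths.} We first show that whp, for all $j\ge J$,
\begin{equation}\label{eq:directed}
\text{every directed path whose edges are completed during $I_j$ has length at most $CjL_j$.}
\end{equation}
There are at most $N(s_j)\le2e^{3j}$ rings of type $3$ in $I_j$. They divide the rings of type $2$ in $I_j$ into runs. By (E1), a ring of type $2$ or $3$ from a regular state has type $3$ with conditional probability $N/H\ge c/L_j$. So each run has length exceeding $m$ with probability at most $(1-c/L_j)^m$.

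At each ring of type $3$ in $I_j$, place a token on the ringing vertex. Each move of this token from a regular state is completed by a ring of type $1$ or $3$ with conditional probability at least $c/L_j$. After a ring of type $1$ the token never moves again. After a ring of type $3$ its vertex has two free half-edges, and with conditional probability at least $e^{-2}$ neither of them rings in $I_j$. Thus each move is the last one in $I_j$ with conditional probability at least $c/L_j$, and the number of moves also has a tail bounded by $(1-c/L_j)^m$.

Take $m=C'jL_j$ with $C'$ large. A union bound shows that, except with probability $Ce^{-j}$, no run and no token exceeds $m$. By (E3), a directed path follows a single run until its first ring of type $1$ or $3$. After that it either stops or follows one of the tokens. Summing over $j\ge J$ proves \eqref{eq:directed}.

\smallskip
\emph{Connectedness.} By \eqref{eq:tau}, each of the times $\tau_j$, $j\ge J$, equals some $\tau_i\in I_i$ with $i\ge J$. By Lemma~\ref{lem:kernel}(b), all the graphs $\cC_j$ are therefore nonempty and connected, except with probability $\sum_{i\ge J}C/f_i=o(1)$. In that case they increase with $j$. Also $G$ has a unique complex component $\cC$, whose core is $\cC_{j_n}$. Each vertex of $\cC$ is joined to $\cC_{j_n}$ by a directed path made in round $0$. By \eqref{eq:directed} and \eqref{eq:sum}, this path has length at most $\sum_{j\ge J}CjL_j=o(a_n)$.

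\smallskip
\emph{From $\cC_j$ to $\cC_{j-1}$.} Let $j>J$, and call the rounds between $\tau_j$ and $\tau_{j-1}$ \emph{stage $j$}. If this stage is nonempty, then by \eqref{eq:tau} it takes place within $I_j\cup I_{j-1}$, and $\tau_{j-1}\in I_{j-1}$. Let $B_j$ be the number of its cuts that are bridges. Let $Z_j$ be the number of vertices in cycle components of $\cK(\tau_{j-1})$, with $Z_j=0$ if the stage is empty.

A cut that falls on a thread lowers $N$, so at most $Cf_j$ such cuts are made from regular states in $I_j\cup I_{j-1}$. Given the past and that it falls on a thread, each is a bridge with probability at most $C/f_j$, by Lemma~\ref{lem:kernel}(b). Cuts in cycle components are never bridges. Using also Lemma~\ref{lem:kernel}(a), we get
\[
\E[B_j;\cR_J]\le C,\qquad\E[Z_j;\cR_J]\le CL_j.
\]

By Lemma~\ref{lem:delete}, the path in $F$ from a vertex of $\cC_j$ to $\cC_{j-1}$ lies in $\cC_j$. Each of its edges is a bridge cut in stage $j$, an edge peeled in stage $j$, or an edge of a cycle component of $\cK(\tau_{j-1})$. Removing the bridges leaves at most $B_j+1$ pieces. The edges peeled in stage $j$ form trees directed towards their roots, and these trees meet $\cK(\tau_{j-1})$ only at their roots. So each piece consists of at most two directed paths and some edges of a cycle component. By \eqref{eq:directed}, the path has length at most $C(B_j+1)jL_j+Z_j$.

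The sum of these bounds over $j>J$ has expectation $o(a_n)$ on $\cR_J$, by \eqref{eq:sum}. Markov's inequality completes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:mass}}\label{sec:mass}
We treat round $0$ separately. Removing the edges of $\core(G)$ from $G$ leaves a forest. Let $\mathfrak T$ be the set of its trees, which include the tree components of $G$.

\begin{lem}\label{lem:trees}
We have $\max_{T\in\mathfrak T}|T|/|W|\probc0$.
\end{lem}

\begin{proof}
On $\cR_J\cap\{\sigma>s_{2J}\}$ we have $D(\sigma)/N(\sigma)\le C\sum_{j\ge J}D(s_j)/f_j$. So $D(\sigma)/N(\sigma)\probc0$ by \eqref{eq:fj} and \eqref{eq:sum}. In particular $|W|\ge N(\sigma)/D(\sigma)\to\infty$ in probability. Fix $q\in(0,1/2)$. The event
\[
Q=\big\{N(\sigma)>1,\ \ 2(D(\sigma)+2)\le q(N(\sigma)-1)\big\}
\]
holds whp.

For distinct $x,y$, write $x\approx y$ if they lie in the same tree of $\mathfrak T$. Expose $G$ in a different way, by repeatedly pairing the half-edge of a leaf other than $x$ and $y$ until no such leaf remains. Given this exposure, the unpaired half-edges form a configuration model $\cK^{xy}$. Let $D'$ be its maximum degree, and $N'$ its number of half-edges at vertices of degree at least $3$. Let $w_{xy}$ be the number of vertices in those components of $G$ that contain an edge of $\cK^{xy}$. Let $E_{xy}$ be the event that $x$ and $y$ both have positive degree in $\cK^{xy}$ and that $2D'\le q(N'-1)$. Both $w_{xy}$ and $E_{xy}$ are determined by the exposure.

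We claim that on $E_{xy}$ the conditional probability of $x\approx y$ is at most $q$. If neither vertex is a leaf of $\cK^{xy}$, both lie in $\core(G)$, and $x\not\approx y$. So suppose $x$ is a leaf. Follow the path from $x$ until it reaches $y$ or a vertex of degree at least $3$. The half-edge at which it stops is uniform among those at which it could stop, so it reaches $y$ with probability at most $D'/N'$. If it stops at $z\ne y$, then $x\approx y$ requires that $y$ is also a leaf and that the path from $y$ reaches $z$ before any other vertex of degree at least $3$. This has probability at most $D'/(N'-1)$, which proves the claim.

Suppose $Q$ holds and $x,y\in T\in\mathfrak T$. The path from $x$ to $y$ in $T$ survives in $\cK^{xy}$. Moreover $\cK^{xy}$ is $\core(G)$ together with at most two paths, so $D'\le D(\sigma)+2$ and $N'\ge N(\sigma)$. Thus $E_{xy}$ holds, and $w_{xy}\le|W|+|T|$.

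On the other hand, on $E_{xy}\cap\{x\not\approx y\}$ no component of $\cK^{xy}$ with an edge is a tree, since such a tree would have $x$ and $y$ as its leaves. So in that case $x,y\in W$ and $w_{xy}=|W|$. Therefore
\[
\E\Big[\ind_Q\sum_{T\in\mathfrak T}\frac{|T|(|T|-1)}{(|W|+|T|)^2}\Big]
\le\sum_{x\ne y}\E\big[w_{xy}^{-2};\,E_{xy},\,x\approx y\big]
\le\frac q{1-q}\sum_{x\ne y}\E\big[w_{xy}^{-2};\,E_{xy},\,x\not\approx y\big]\le2q.
\]
Since $q$ is arbitrary and $|W|\to\infty$ in probability, the lemma follows.
\end{proof}

By Lemma~\ref{lem:trees}, whp the two tokens occupy distinct vertices of $\cK(\sigma)$ at time $\sigma$. Consider a later round that starts with the tokens at distinct vertices of the core. A token \emph{wakes} when a ring of type $2$ first occurs at its vertex in that round. From then until the end of the round, call a ring \emph{dangerous} if it has type $1$ or occurs at the vertex occupied by the other token.

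A token moves only after waking. If no dangerous ring occurs for either token, then by (E2) they end the round at distinct vertices of the core.

Suppose a token wakes from a regular state in $I_j$. By (E2), at each later moment of the round at most $D(s_j)+1$ free half-edges would give a dangerous ring, while at least $cf_j$ would give a ring of type $3$. The round has at most two rings of type $3$. Comparing rates, the conditional expected number of dangerous rings in the round is at most $C(D(s_j)+1)/f_j$.

At the end of the round, either the token has left the core for good or its vertex has two free half-edges. In the second case, with conditional probability at least $e^{-2}$, neither of them rings in $I_j$. So given $\cF_{s_j}$, the token wakes at most $e^2$ times in $I_j$ on average. By \eqref{eq:fj} and \eqref{eq:sum}, the probability that a dangerous ring occurs by time $\tau_J$ is at most
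\[
o(1)+C\sum_{j\ge J}\frac{1+\E D(s_j)}{f_j}=o(1).
\]

Hence whp the tokens occupy distinct vertices of $\cK(\tau_J)$ at time $\tau_J$. By Lemma~\ref{lem:kernel}(a), whp both vertices are in $\cC_J$. In particular a uniform vertex of $W$ lies in $\cC$ whp, so $|\cC|/|W|\probc1$. Every other component of $G$ is contained in $W\setminus\cC$ or belongs to $\mathfrak T$. So $\cC$ is whp the largest component.\qed

\subsection{Simple graphs, and necessity of the condition on $\Delta$}\label{sec:simple}
Let $S$ be the event that $G$ is simple. Janson \cite[Theorem 1.1]{Jan} proved that $\liminf\pr(S)>0$ if $m_1\to\infty$ and $m_2=O(m_1)$.

\begin{proof}[Proof of convergence in Theorem~\ref{thm:main} for $\overline M^{\vd}$]
We keep the notation of Section~\ref{sec:conv}. Let $S_0\in\cH$ be the event that the edges outside $\cC_*$ include no loop and no parallel pair. It is enough to show that $\pr(S_0\setminus S)\to0$. Indeed, \eqref{eq:law} and \eqref{eq:close} then give, for bounded Lipschitz $\psi$,
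\[
\E[\psi(a_n^{-1}M^{\vd});S]=\E[\psi(\widehat M_n);S_0]+o(1)=\E[\psi(\cM)]\,\pr(S)+o(1).
\]

Since $k^2=o(b)$, whp every thread of $\cC_*$ has at least three edges, so $\cC_*$ is simple. It remains to rule out an edge of $\cK(\tau_*)$ parallel to an edge that was paired earlier.

For a core time $\tau$, let $\Gamma(\tau)$ be the number of non-loop edges already paired whose two ends are both in $\cK(\tau)$. Given $\cF_\tau$, the expected number of pairs consisting of such an edge and a parallel edge of $\cK(\tau)$ is at least $\Gamma(\tau)/H(\tau)$. If $D(\tau)\le3$, it is at most $9\Gamma(\tau)/(H(\tau)-1)$.

The expected number of parallel pairs in $G$ is $O(m_2^2/m_1^2)=O(1)$. Hence
\[
\Gamma(\tau_{2J})=O_P(H(\tau_{2J}))=O_P(a_ne^{4J}).
\]
Whp $\tau_{2J}\in I_{2J}$ and $D(\tau_{2J})\le3$. In that case, for each edge counted by $\Gamma(\tau_{2J})$, both ends retain two free half-edges at time $s_{J+3}$ with conditional probability $O(e^{-4J})$. An edge paired after $\tau_{2J}$ with both ends in $\cK(\tau_*)$ uses rings of type $3$, so there are at most $N(\tau_{2J})=O_P(e^{6J})$ of those. By \eqref{eq:slow}, $\Gamma(\tau_*)=O_P(a_n)=o_P(H(\tau_*))$, and the upper bound above completes the proof.
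\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
Suppose $\Delta\varrho\ge c>0$ along a subsequence, and fix $\eps>0$. Take $J$ large but fixed. By \eqref{eq:R}, \eqref{eq:tau} and Lemma~\ref{lem:sigma}, the following hold with probability at least $1-\eps$ for large $n$. We have $\tau_J\in I_J$ and $ce^J\le N(\tau_J)\le2e^{3J}$. We have $H(\tau_J)\ge ca_n$. Finally, a vertex $o$ of degree $\Delta$ has degree at least $4$ in $\cK(\tau_J)$, because $X_o(s_{J-1})$ is binomial with mean at least $ce^{J-2}$.

The number of threads is then bounded in $n$. By Lemma~\ref{lem:kernel}(a), after increasing $J$ if necessary, there is $\delta>0$ such that with probability at least $1-2\eps$ the heaviest edge of every thread is at distance at least $\delta a_n$ from both ends of the thread. All other edges of the threads are in $F$. So $F$ contains four paths of length at least $\delta a_n$ that start at $o$ and are otherwise disjoint. They lie in a complex component, which is whp the largest component by Propositions~\ref{prop:height} and~\ref{prop:mass}.

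Consider the compact metric spaces containing points $o,x_1,\dots,x_4$ with $d(o,x_i)\ge\delta$ and $d(x_i,x_j)=d(x_i,o)+d(o,x_j)$ for $i\ne j$. They form a GH-closed set, which contains no binary real tree. By Theorem~\ref{thm:known}(a), $a_n^{-1}M^{\vd}$ does not converge to $\cM$. Taking $2\eps<\liminf\pr(S)$ gives the same conclusion for $\overline M^{\vd}$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor}}
(a) We have $h(s)\le m_2s^2$ and $f(s)\ge3s^3\#\{v:d_v\ge3\}$. So $L(s)\le Cm_2/(m_3s)=Ca_n\varrho/s$, and the integral in Assumption~\ref{ass}(ii) is at most $Ca_n\int_\lambda^\infty u^{-2}\log u\,du$.

(b) Here $m_1,m_2,m_3,R$ and $\#\{v:d_v\ge3\}$ are all of order $n$, and $\Delta^3=o(n)$ by uniform integrability. So Theorem~\ref{thm:main} applies, with $a_n\sim\beta(\nu)n^{1/3}$.

The constant in \cite[Conjecture 7.2]{AS} is $\E Y\,(\E Y^3-4\E Y)^{-2/3}$. Here $Y$ is the $p$-thinning of a variable $\xi$ with law $\nu$, and $p=\E\xi/\E(\xi)_2$. We have $\E Y=\E(Y)_2=p^2\E(\xi)_2$, and hence $\E Y^3-4\E Y=\E(Y)_3=p^3\E(\xi)_3$. So that constant equals $\beta(\nu)$.

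(c) Now $m_1,m_2,R\asymp n$, while $m_3\asymp n\log n$ and $\Delta^3\asymp n$. Thus $a_n\asymp1/(\varrho\log n)$, and only Assumption~\ref{ass}(ii) needs checking. Keeping the terms with $d_v\le3/s$ in \eqref{eq:hf} for small $s$, and using the bound on $f$ from (a) otherwise, gives $f(s)\ge cns^3\log(e/s)$ on $[\varrho,1]$. So $L(s)\le C/(s\log(e/s))$. Splitting the integral at $\sqrt\varrho$ bounds it by
\[
\frac C{\varrho\log n}\int_\lambda^\infty u^{-2}\log u\,du+C\varrho^{-1/2}\log n,
\]
and the second term is $o(a_n)$.\qed

\subsection{Proof of Theorem~\ref{thm:reg}}
By passing to subsequences, we may assume that $d$ is constant or that $d\to\infty$. The first case is covered by Corollary~\ref{cor}(b). So let $d\to\infty$, in which case the scaling factor is $(1+o(1))n^{-1/3}$. In this section $G=\overline\cG_{n,d}$, $\kappa$ is a large constant, and $C$ may depend on $\kappa$.

\begin{lem}\label{lem:tv}
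List the edges of $G$ in uniform order with independent uniform orientations. Uniformly in $t\le\kappa n$, the law of the first $t$ entries is within total variation distance $o(1)$ of a law with the following property. Given the degrees they form, the entries are uniform among all lists of oriented edges that form a simple graph with those degrees.
\end{lem}

\begin{proof}
Let $G'$ be the graph formed by the first $i<t$ entries. Let $g_v$ be the degree of $v$ in $G'$, and put $r_v=d-g_v$ and $\Sigma=nd-2i$. Call $(u,v)$ \emph{open} if $u\ne v$ and $uv\notin G'$. Given the first $i$ entries, $G$ is uniform among the $d$-regular graphs containing $G'$. For open pairs put $\pi_{uv}=\pr(uv\in G\mid G')$. The next entry is $(u,v)$ with probability $\pi_{uv}/\Sigma$.

We compare this with the Markov chain $\mathbb Q$ that chooses an open pair with probability $r_ur_v/Z_i$, where $Z_i=\sum_{\text{open}}r_ur_v$. Let $\chi_i^2$ be the $\chi^2$-divergence of the true transition law from this one. We shall show that
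\begin{equation}\label{eq:chi}
\E\chi_i^2\le C/(nd).
\end{equation}

\emph{An upper bound on $\pi$.} We claim that
\begin{equation}\label{eq:pi}
\pi_{uv}\le10d/n.
\end{equation}
This is trivial if $d\ge n/10$. Otherwise suppose $uv\in G$. Choose an oriented edge $xy$ of $G\setminus G'$ such that $x$ is neither equal nor adjacent to $u$, and $y$ is neither equal nor adjacent to $v$. Replace $uv,xy$ by $ux,vy$. There are at least $nd-2i-2d(d+1)\ge nd/2$ choices, and each resulting graph arises in at most $d^2$ ways. This proves \eqref{eq:pi}.

\emph{Comparing two vertices.} Fix $v\ne w$, and define
\[
S_v=\{x\ne w:\ xv\in G\setminus G',\ xw\notin G\},
\]
with $S_w$ defined symmetrically. Let $U=S_v\cup S_w$. Any redistribution of $U$ between $v$ and $w$ that preserves $|S_v|$ gives another $d$-regular graph containing $G'$. So, given $G'$, $U$, $|S_v|$ and all other edges, $S_v$ is a uniform subset of $U$ of its size. If $(u,v)$ and $(u,w)$ are open, it follows that $r_w\pi_{uv}-r_v\pi_{uw}=\E[\zeta_u\mid G']$, where
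\[
\zeta_u=(r_w-r_v)\ind_{\{uv,uw\in G\}}+\ind_{\{u\in U\}}\frac{r_w|S_v|-r_v|S_w|}{|U|}.
\]
Put $\zeta_u=0$ for all other $u$. Since $\zeta_u=0$ unless $uv\in G$ or $uw\in G$, the Cauchy--Schwarz inequality and \eqref{eq:pi} give
\begin{equation}\label{eq:cs}
(r_w\pi_{uv}-r_v\pi_{uw})^2\le(20d/n)\,\E[\zeta_u^2\mid G'].
\end{equation}

Now condition on $G$ instead, so that $G'$ is a uniform set of $i$ of its edges. Let $z=z_{vw}$ be the number of common neighbours of $v$ and $w$, plus $1$ if $vw\in G$. Then $\sum_{v\ne w}z_{vw}=nd^2$. Exactly $y=d-z$ neighbours of $v$ are neither equal nor adjacent to $w$. Let $\alpha_v$ be the number of edges of $G'$ joining $v$ to these, and put $\gamma_v=g_v-\alpha_v$. Define $\alpha_w$ and $\gamma_w$ symmetrically, and write $\alpha=\alpha_v+\alpha_w$, $\gamma=\gamma_v+\gamma_w$ and $g=\alpha+\gamma$.

We have $|S_v|=y-\alpha_v$ and $r_v=|S_v|+z-\gamma_v$, so
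\[
\big|r_w|S_v|-r_v|S_w|\big|\le z|\alpha_v-\alpha_w|+\gamma|U|.
\]
If $U\neq\emptyset$ then $(\alpha_v-\alpha_w)^2/|U|\le\alpha^2/y$. For $\alpha\le y$ this holds because $|U|\ge y$, and for $\alpha>y$ because $|\alpha_v-\alpha_w|\le|U|$. Hence, with the middle term absent when $y=0$,
\[
\sum_u\zeta_u^2\le zg^2+2z^2\alpha^2/y+4d\gamma^2.
\]

Any $j$ given edges of $G$ all lie in $G'$ with probability at most $(2\kappa/d)^j$. So $g$ has bounded moments, and
\[
\E[(1+g)\alpha^2\mid G]\le Cy/d,\qquad\E[(1+g)\gamma^2\mid G]\le Cz/d.
\]
Also, $\zeta_u$ is determined by $G$ and the edges of $G'$ at $v$ and $w$. Given these, $g_u$ has bounded mean whenever $\zeta_u\ne0$. Altogether,
\begin{equation}\label{eq:zeta}
\E\Big[\sum_u(1+g_u)(1+g_v)\zeta_u^2\ \Big|\ G\Big]\le Cz_{vw}.
\end{equation}

\emph{Proof of \eqref{eq:chi}.} The divergence $\chi_i^2$ is the variance of the likelihood ratio, so it is at most the mean square deviation of that ratio from $Z_i/\Sigma^2\le1$. This gives
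\[
\chi_i^2\le\frac1{\Sigma^2}\sum\frac{(\Sigma\pi_{uv}-r_ur_v)^2}{r_ur_v},
\]
where the sum is over open pairs with $r_ur_v>0$. The numbers $\pi_{uw}$ sum to $r_u$ over $w$, so
\[
\Sigma\pi_{uv}-r_ur_v=\sum_{w:\,(u,w)\text{ open}}(r_w\pi_{uv}-r_v\pi_{uw})+\pi_{uv}\sum_{w:\,(u,w)\text{ not open}}r_w.
\]
The last term is at most $10(1+g_u)d^2/n$. We have $\Sigma\ge nd/2$, and $d/r_u\le1+g_u$ when $r_u\ge1$. Therefore
\[
\chi_i^2\le\frac C{nd^4}\sum_{u,v,w}(1+g_u)(1+g_v)(r_w\pi_{uv}-r_v\pi_{uw})^2+\frac C{n^4}\sum_{u,v}(1+g_u)^3(1+g_v).
\]
By \eqref{eq:cs} and \eqref{eq:zeta}, the expectation is at most $\frac C{nd^4}\cdot\frac dn\cdot nd^2+\frac C{n^2}$. This proves \eqref{eq:chi}.

\emph{Conclusion.} Relative entropy is at most the $\chi^2$-divergence. By the chain rule and \eqref{eq:chi}, the law of the first $t$ entries has relative entropy $O(1/d)$ with respect to $\mathbb Q$. By Pinsker's inequality the total variation distance is $o(1)$.

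Let $g_v$ now denote the degrees after $t$ steps. Under $\mathbb Q$ a list has probability $\prod_v(d)_{g_v}/\prod_{i<t}Z_i$, and
\[
Z_i=(nd-2i)^2-(n+2i)d^2+O\Big(d\sum_vg_v^2\Big).
\]
The event $\sum_vg_v^2\le n\sqrt d$ holds whp. On it, $\prod_iZ_i$ is $1+O(d^{-1/2})$ times a deterministic number. So, given such degrees, $\mathbb Q$ is uniform up to a factor $1+o(1)$.
\end{proof}

\begin{proof}[Completing the proof of Theorem~\ref{thm:reg}]
Take the weights uniform on $[0,1]$, and let $G_p$ consist of the edges of weight at most $p$. Put $p_i=2^i\kappa/d$.

The degrees of $G_{p_0}$ are $\mathrm{Binomial}(d,\kappa/d)$. Given $G$, two of them are independent unless the vertices are adjacent, and then they share one edge, which is present with probability $\kappa/d$. So Chebyshev's inequality shows that the empirical degree distribution converges in probability to $\nu=\mathrm{Poisson}(\kappa)$, together with its third moment. For this law $\beta(\nu)=1$.

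The number of edges of $G_{p_0}$ is independent of $G$ and of the order of the weights, and whp it is at most $\kappa n$. Let $A$ be the largest component of $G_{p_0}$, and $M_A$ its MST. Lemma~\ref{lem:tv} and Corollary~\ref{cor}(b) give
\begin{equation}\label{eq:A}
n^{-1/3}M_A\weakc\cM.
\end{equation}
The tree $M_A$ is the restriction to $A$ of the MST of $G$.

Whp all nontrivial adjacency eigenvalues of $G$ are $O(\sqrt d)$. This is \cite[Theorem 1.1]{CGJ} for $d\le n^{2/3}$ and \cite[Theorem A]{TY} for $n^{2/3}\le d\le n/2$, and it follows for $d>n/2$ by taking complements. Hence whp every vertex set $U$ with $|U|\le n/2$ has at least $d|U|/4$ edges leaving it. Condition on such a $G$, which in particular is connected.

For $p\in[p_0,1]$, call $U$ \emph{$p$-isolated} if it induces a connected subgraph of $G_{2p}$ and no edge of $G_p$ leaves it. At most $(ed)^{u-1}$ subtrees of $G$ with $u$ vertices contain a given vertex. So for $u\le n/2$ and $\kappa$ large, the expected number of $p$-isolated sets of size $u$ containing a given vertex is at most
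\[
(2epd)^{u-1}e^{-pdu/4}\le e^{-\kappa u/8}.
\]
This has two consequences. First, with probability at least $1-2e^{-\kappa/16}$ we have $|A|\ge(1-e^{-\kappa/16})n$. Second, whp there is no $p_i$-isolated set of size between $\log n$ and $n/2$, for any $i$ with $p_i\le1$.

Assume both. Let $A_i$ be the component of $G_{p_i}$ containing $A$, so that $A_i=G$ once $p_i\ge1$. The path in the MST from a vertex of $A_{i+1}$ to $A_i$ lies in $G_{p_{i+1}}$. Apart from its last vertex, it lies in one component of the graph obtained from $G_{p_{i+1}}$ by deleting the vertices of $A_i$. That component is $p_i$-isolated and has at most $n/2$ vertices, so it has at most $\log n$.

Summing over $i$, every vertex is within distance $O(\log^2n)$ of $M_A$. Thus, with probability at least $1-2e^{-\kappa/16}-o(1)$,
\[
d_{\mathrm{GHP}}\big(n^{-1/3}\overline M_{n,d},\,n^{-1/3}M_A\big)\le e^{-\kappa/16}+o(1).
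\]
Combine this with \eqref{eq:A}, and let $n\to\infty$ and then $\kappa\to\infty$.
\end{proof}

\section{Discussion}\label{sec:disc}

\noindent\textbf{(a) The exact domain of attraction.} Within the class given by Assumption~\ref{ass}, Theorem~\ref{thm:main} is an equivalence. By Corollary~\ref{cor}(a), this settles every sequence above the critical window with $m_3=O(\#\{v:d_v\ge3\})$. For arbitrary sequences, Remark~\ref{rem:example} shows that some condition like Assumption~\ref{ass}(ii) is needed. We do not claim that (ii) itself is necessary, and we have not found a criterion that is necessary and sufficient for all degree sequences.

\medskip
\noindent\textbf{(b) Other graphs.} For uniform simple graphs with $m_2/m_1\to\infty$, we have treated only regular degrees. Beyond that case one would need an analogue of Lemma~\ref{lem:tv}. The universality predicted in \cite[Section 7]{AS} for the hypercube and for high-dimensional tori is not addressed here, because our exploration relies on the core remaining a configuration model at every step.

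\end{document}
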